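\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ps}{{p^\ast}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\bM}{\mathbf M}
\newcommand{\ba}{\mathbf a}
\newcommand{\sM}{\mathsf M}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ep}{\varepsilon}
\newcommand{\tw}{\tilde w}
\newcommand{\tz}{\tilde z}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}\ }

\title{\textbf{Classification of the limits of the $p$-Sobolev flow}}
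\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{MSC2020---} Primary: 35B40, 35B44. Secondary: 35B33, 35K67, 35K92.

\begin{abstract}
We determine the behavior at infinite time of the $p$-Sobolev flow for all $1<p<n$. On a smooth bounded convex domain every nonnegative solution, whatever its energy, concentrates at finitely many distinct interior points. Exactly one Talenti bubble forms at each point, the bubbles have comparable heights, and the solution approaches an explicit profile uniformly in relative error. Unless the limit points satisfy a degeneracy condition, the heights grow like $t^{(p-1)/p}$, with constants determined by the $p$-harmonic Green function. On an arbitrary smooth domain we classify the limits below the energy of two bubbles, and at every energy provided that no volume escapes to the boundary.
\end{abstract}

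\tableofcontents

\section{Introduction}

Fix $n\ge2$, $1<p<n$ and a bounded domain $\Omega\subset\R^n$ with smooth boundary, and put $\ps=np/(n-p)$ and $q=\ps-1$. The \emph{$p$-Sobolev flow} is the system
\begin{equation}\label{pS}
\begin{cases}
\partial_tu^q-\Delta_pu=\lambda(t)u^q&\text{in }\Omega\times(0,\infty),\\
\|u(t)\|_{\ps}=1&\text{for }t\ge0,\\
u=0&\text{on }\partial\Omega\times(0,\infty),\\
u(\cdot,0)=u_0&\text{in }\Omega,
\end{cases}
\end{equation}
where $0\le u_0\in W^{1,p}_0(\Omega)\cap L^\infty(\Omega)$ and $\|u_0\|_\ps=1$. The multiplier $\lambda(t)=\|\nabla u(t)\|_p^p$ decreases to a limit $\lambda_\infty\ge S$, where $S=\inf\|\nabla f\|_p^p/\|f\|_\ps^p$ is the Sobolev constant. Kuusi, Misawa and Nakamura \cite{KMN1,KMN2} proved regularity and global existence for $p\ge2$, and named the classification of the limits as $t\to\infty$ as the next problem. Up to a factor, the stationary states are the solutions of
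\begin{equation}\label{stat}
-\Delta_p\varphi=\varphi^q,\quad\varphi>0\quad\text{in }\Omega,\qquad\varphi=0\quad\text{on }\partial\Omega .
\end{equation}
A star-shaped domain has none, so there the volume $u^\ps dx$ must concentrate. Compactness theory describes $u$ along subsequences as a stationary state, possibly zero, plus bubbles. It does not say whether the bubbles can pile up, collide, wander or reach the boundary, nor how fast they concentrate. We answer these questions.

We use the exponents
\[
p'=\frac p{p-1},\qquad\alpha=\frac{n-p}p,\qquad\beta=\frac{n-p}{p-1},\qquad\sigma=\ps-p,
\]
and the functions
\[
U(y)=(1+\gamma|y|^{p'})^{-\alpha},\qquad\Gamma(y)=\gamma^{-\alpha}|y|^{-\beta},\qquad\gamma=\beta^{-1}n^{-1/(p-1)} .
\]
Then $-\Delta_pU=U^q$, and $\Gamma$ is the $p$-harmonic tail of $U$. The function $U_{a,\mu}(x)=\mu^{-\alpha}U((x-a)/\mu)$ is the \emph{bubble} with center $a$, scale $\mu$ and height $M=\mu^{-\alpha}$. Given distinct points $\ba=(a_1,\dots,a_k)$ of $\Omega$ and heights $\bM\in(0,\infty)^k$, let $G_{\bM,\ba}$ be the $p$-harmonic function in $\Omega\setminus\{a_1,\dots,a_k\}$ that vanishes on $\partial\Omega$ and satisfies
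\begin{equation}\label{Green}
G_{\bM,\ba}(x)=M_i^{-\frac1{p-1}}\,\Gamma(x-a_i)-H_i(\bM,\ba)+o(1)\qquad\text{as }x\to a_i .
\end{equation}
This also defines the numbers $H_i$; see Lemma~\ref{lem:Green}. For $k=1$ we have $H_1(M,a)=M^{-1/(p-1)}\mathcal R(a)$, where $\mathcal R>0$ is the $p$-harmonic Robin function. Finally, with $\mu_i=M_i^{-1/\alpha}$, set
\[
P_{\bM,\ba}(x)=G_{\bM,\ba}(x)\prod_{i=1}^k\frac U\Gamma\Big(\frac{x-a_i}{\mu_i}\Big),\qquad
c_*=\frac{(p-1)(n+1)}q\,\frac{\int_{\R^n}U^q}{\int_{\R^n}U^\ps}.
\]
The profile $P_{\bM,\ba}$ looks like $U_{a_i,\mu_i}$ near $a_i$ and like $G_{\bM,\ba}$ elsewhere. Our main theorem places no restriction on the energy or the symmetry of $u_0$.

\begin{thm}\label{thm:convex}
Let $\Omega$ be convex and let $u$ solve \eqref{pS}. Then there are an integer $k\ge1$, distinct points $a_1^\infty,\dots,a_k^\infty\in\Omega$, and continuous functions $a_i(t)\to a_i^\infty$ and $M_i(t)\to\infty$, with all ratios $M_i/M_l$ bounded, such that $\lambda_\infty=k^{p/n}S$ and
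\begin{equation}\label{profile}
\lim_{t\to\infty}\ \sup_{x\in\Omega}\bigg|\frac{\lambda_\infty^{1/\sigma}u(x,t)}{P_{\bM(t),\ba(t)}(x)}-1\bigg|=0 .
\end{equation}
In particular $u(t)^\ps dx\rightharpoonup\frac1k\sum_i\delta_{a_i^\infty}$. The heights behave as follows.
\begin{enumerate}
\item[(i)] If some $\bM$ satisfies $H_i(\bM,\ba^\infty)>0$ for all $i$, then
\[
\lim_{t\to\infty}\frac{M_i(t)}{(\lambda_\infty t)^{(p-1)/p}}=A_i ,
\]
where $\mathbf A$ is the unique positive solution of $A_i=p'c_*H_i(\mathbf A,\ba^\infty)$, $1\le i\le k$.
\item[(ii)] Otherwise $k\ge2$ and $c\,t^\nu\le\|u(t)\|_\infty=o(t^{(p-1)/p})$ for large $t$, with $\nu=\nu(n,p)>0$. If $n\ge p^2$, one can take $\nu=\frac{(n-p)(p-1)}{p(n-1)}$.
\end{enumerate}
\end{thm}

Below the energy of two bubbles, convexity is not needed.

\begin{thm}\label{thm:one}
Let $\Omega$ be any smooth bounded domain and suppose that $\lambda_\infty<2^{p/n}S$, as is the case if $\|\nabla u_0\|_p^p<2^{p/n}S$. If $\lambda_\infty>S$, then $u$ is bounded and $\lambda_\infty^{1/\sigma}u(t)$ approaches the set of solutions of \eqref{stat} uniformly in relative error. If $\lambda_\infty=S$, then the conclusions of Theorem~\ref{thm:convex} hold with $k=1$, and
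\begin{equation}\label{rate1}
\lim_{t\to\infty}t^{-\frac{p-1}p}\|u(t)\|_\infty=S^{-1/\sigma}\big(p'c_*S\,\mathcal R(a_1^\infty)\big)^{\frac{p-1}p}.
\end{equation}
\end{thm}

Both theorems rest on the following one. Here and below $d(x)=\operatorname{dist}(x,\partial\Omega)$.

\begin{thm}\label{thm:general}
Let $\Omega$ be any smooth bounded domain and assume that
\begin{equation}\label{tight}
\lim_{\delta\to0}\ \limsup_{t\to\infty}\int_{\{d<\delta\}}u(t)^\ps\,dx=0 .
\end{equation}
Then $\|u(t)\|_\infty\le C(1+t)^{(p-1)/p}$, and every sequence $t_j\to\infty$ has a subsequence along which one of the following holds.
\begin{enumerate}
\item[(a)] $\lambda_\infty^{1/\sigma}u(t_j)/\varphi\to1$ uniformly in $\Omega$ for a solution $\varphi$ of \eqref{stat}.
\item[(b)] $\lambda_\infty=k^{p/n}S$ and $\lambda_\infty^{1/\sigma}u(t_j)/P_{\bM_j,\ba_j}\to1$ uniformly in $\Omega$, where the $k$ heights tend to infinity with bounded ratios and the $k$ centers converge to distinct points of $\Omega$.
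\end{enumerate}
\end{thm}

Thus there are no bubble towers, no clusters, and no bubbles on top of a stationary state. The results also describe extinction for the prototype equation $\partial_s\hat u^q=\Delta_p\hat u$, through the change of variables in Proposition~\ref{prop:flow}. In case (i), if $s_*$ is the extinction time, then
\[
\|\hat u(s)\|_\infty\sim C(s_*-s)^{1/\sigma}\,|\log(s_*-s)|^{(p-1)/p}.
\]
This covers every radial solution in a ball, since symmetry forces $k=1$.

Some questions remain open. We do not prove \eqref{tight} for nonconvex domains at higher energies. In Theorem~\ref{thm:general} we do not show that $\varphi$ is independent of the subsequence, or that (a) and (b) cannot both occur. We also do not construct solutions with $k\ge2$.

\smallskip

For $p=2$, \eqref{pS} is the Yamabe flow with Dirichlet data. Convergence on closed manifolds was studied by Ye \cite{Ye}, Schwetlick and Struwe \cite{SS} and Brendle \cite{Br}. On bounded domains, Galaktionov and King \cite{GK} derived the logarithmic extinction rate for radial solutions in a ball. Sire, Wei and Zheng \cite{SWZ} constructed solutions with several bubbles. The closest earlier work is that of Jin and Xiong \cite{JX1,JX2}. For $p=2$ they proved \eqref{tight} and a bubble decomposition along subsequences, and they classified the dynamics below the energy of two bubbles. Theorem~\ref{thm:one} is the quasilinear counterpart of that classification. For $p=2$ the condition in Theorem~\ref{thm:convex}(i) is the positive definiteness of the interaction matrix of Bahri, Li and Rey \cite{BLR}. See \cite{KiMe} for multi-bubble rigidity for the critical heat equation, and \cite{BH,SV,BF} for subcritical extinction profiles. For $p\ne2$ we know of no earlier result that goes beyond decompositions along subsequences, even for radial solutions in a ball.

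\smallskip

The proofs for $p=2$ use the evolution equation of the scalar curvature, the Kelvin transform and the \L ojasiewicz--Simon inequality. For $p\neq2$ the first degenerates on the critical set of $u$, and the other two are not available. Our proof has four parts.

First, a De Giorgi iteration shows that the solution is close, in relative error, to the $p$-Laplace potential of its own $q$-th power. This potential solves a critical elliptic equation with almost constant coefficient. Second, we obtain a sharp pointwise estimate near one bubble from barriers and a Liouville theorem. It yields the law $M_i'\approx c_*H_i$, with errors that depend only on the neighborhood of that bubble. Third, we apply this law to the highest bubble at times when the maximum of the solution sets a record. At such times all bubbles must be comparable, and a monotonicity formula for the volume keeps them so. Fourth, in convex domains a Pohozaev identity gives an inequality of \L ojasiewicz type, which makes the centers converge.

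Several ingredients are borrowed. The study of a bubble out to the first radius where the solution departs from it comes from Schoen's theory of simple blow-up points (see \cite{LZ}). The use of Wolff potentials at the point of departure, in Lemma~\ref{lem:sign}, appears in Zhang's elliptic Harnack inequality \cite{Zh}. Formula \eqref{volume} is taken from \cite{JX2}, where $p=2$. The moving planes in Section~\ref{sec:planes} follow \cite{FLN,JX1}, and the summation in Section~\ref{sec:centers} follows Simon \cite{Si}.

\smallskip

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:elliptic} contains the reduction to an elliptic equation and Section~\ref{sec:bubble} the law of motion. Theorem~\ref{thm:general} is proved in Section~\ref{sec:general}, and Theorems~\ref{thm:convex} and~\ref{thm:one} in Section~\ref{sec:main}. Four technical lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

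Constants $c,C>0$ may depend on $n$, $p$, $\Omega$ and $u_0$, but never on time. We write $X\approx Y$ if $cY\le X\le CY$. For $\cA(\xi)=|\xi|^{p-2}\xi$ we have
\begin{equation}\label{alg}
(\cA(\xi)-\cA(\xi'))\cdot(\xi-\xi')\approx(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2 .
\end{equation}
We use the identities $\alpha q=n-\alpha$, $\beta=\alpha p'$, $\beta q=n+p'$, $\sigma=p/\alpha$ and
\begin{equation}\label{gradU}
|\nabla U|^p=\tfrac{\beta\gamma}n|y|^{p'}U^{q+1}.
\end{equation}

\subsection{The Rescaled Flow}

By a solution of \eqref{pS} we mean a nonnegative distributional solution that is bounded on finite time intervals, belongs to $C([0,\infty);L^\ps)\cap L^\infty_{\rm loc}([0,\infty);W_0^{1,p})$, and satisfies $\partial_tu^q\in L^1_{\rm loc}((0,\infty);L^1)$. The solutions of \cite{KMN2} are of this kind. Put $\cP f=\partial_\tau f^q-\Delta_pf-f^q$.

\begin{lem}[Comparison]\label{lem:comp}
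Let $f$ and $g\ge0$ be bounded functions on a bounded cylinder, with gradients in $L^p$ and $\partial_\tau f^q,\partial_\tau g^q\in L^1$. If $\cP f\le\cP g$ on $\{f>g\}$ and $(f-g)_+$ vanishes on the parabolic boundary, then $f\le g$.
\end{lem}

\begin{proof}
Test with $\min\{(f-g)_+/\delta,1\}$ and let $\delta\to0$. By \eqref{alg} we get $\frac d{d\tau}\int(f^q-g^q)_+\le\int(f^q-g^q)_+$.
\end{proof}

\begin{prop}\label{prop:flow}
Problem \eqref{pS} has a unique solution. It has the form $u(t)=w(\tau)/\|w(\tau)\|_\ps$, where $\tau=\tau(t)$ is increasing, $\tau/t\to\lambda_\infty$, and
\begin{equation}\label{weq}
\partial_\tau w^q=\Delta_pw+w^q\quad\text{in }\Omega\times(0,\infty),\qquad w=0\quad\text{on }\partial\Omega\times(0,\infty).
\end{equation}
Let $\kappa=\sigma/q$, $\cV=\int w^\ps$ and $\cE=\frac1p\int|\nabla w|^p-\frac1\ps\cV$. Then $\cV$ decreases to $\cV_\infty=\lambda_\infty^{n/p}$, $\|\nabla w\|_p^p\to\cV_\infty$, and $\cE$ decreases to a limit $\cE_\infty$. Moreover,
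\begin{gather}
\frac{4q}{(\ps)^2}\int_{\tau_1}^{\tau_2}\!\!\int_\Omega|\partial_\tau w^{\ps/2}|^2\le\cE(\tau_1)-\cE(\tau_2),\label{diss}\\
\cV(\tau)-\cV_\infty=n\int_0^\infty\kappa e^{-\kappa s}\big(\cE(\tau+s)-\cE_\infty\big)\,ds\ge0,\label{volume}\\
-\Delta_pw(\tau)\ge-w(\tau)^q\qquad\text{for a.e. }\tau\ge\kappa^{-1}\log2 .\label{BC}
\end{gather}
\end{prop}

\begin{proof}
Consider $\partial_s\hat u^q=\Delta_p\hat u$ with initial value $u_0$ and zero lateral values. The implicit scheme $\hat u_j^q-h\Delta_p\hat u_j=\hat u_{j-1}^q$ converges to a weak solution with $0\le\hat u\le\|u_0\|_\infty$ \cite{AL,MN}. Nonnegative weak solutions with zero lateral values obey the comparison principle \cite[Chapter 4]{BDGLS}, so $\hat u$ is unique. Test the scheme with $\hat u_j-\hat u_{j-1}$ and use $(a^q-b^q)(a-b)\ge4q(\ps)^{-2}(a^{\ps/2}-b^{\ps/2})^2$. This gives
\[
\frac1p\|\nabla\hat u(s_2)\|_p^p+\frac{4q}{(\ps)^2}\int_{s_1}^{s_2}\!\!\int|\partial_s\hat u^{\ps/2}|^2\le\frac1p\|\nabla\hat u(s_1)\|_p^p
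\]
for $s_1=0$, and then for all $s_1$ by uniqueness. Also $\frac q\ps\frac d{ds}\|\hat u\|_\ps^\ps=-\|\nabla\hat u\|_p^p$. By these relations and the Cauchy--Schwarz inequality, the quotient $Q=\|\nabla\hat u\|_p^p/\|\hat u\|_\ps^p$ is nonincreasing, and $\frac d{ds}\|\hat u\|_\ps^\sigma=-\kappa Q$. Hence $\hat u$ vanishes at a finite time $s_*$.

As in \cite{BeCr}, comparing $\hat u$ with the solutions $\theta^{1/\sigma}\hat u(x,s/\theta)$, $\theta>1$, shows that $s^{-1/\sigma}\hat u$ is nonincreasing in $s$. For a.e.\ $x$ the function $\hat u^{\ps/2}$ is absolutely continuous in $s$. Together these facts give $\partial_s\hat u^q\in L^1_{\rm loc}((0,\infty);L^1)$ and $\Delta_p\hat u\le\hat u^q/(\kappa s)$.

Now set
\[
w=(\kappa(s_*-s))^{-1/\sigma}\hat u,\qquad\tau=\kappa^{-1}\log\frac{s_*}{s_*-s},\qquad dt=\cV^{-p/n}d\tau .
\]
A direct computation gives \eqref{weq}, \eqref{diss} and \eqref{BC}, and shows that $u=w/\|w\|_\ps$ solves \eqref{pS} with $\lambda=Q$. Conversely, a solution of \eqref{pS} is turned into a solution of the prototype equation by a time-dependent factor and a change of time, which gives uniqueness. The formula $\cV^{p/n}=(s_*-s)^{-1}\int_s^{s_*}Q$ gives the stated limits. Finally $\cV'=\kappa(\cV-n\cE)$ and $\cV$ is bounded, which gives \eqref{volume}.
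\end{proof}

From now on we work with $w$, and $s$ denotes a shift of the time $\tau$. Note that $\lambda_\infty^{1/\sigma}u/w\to1$.

\subsection{Known Results}

\begin{enumerate}
\item[(K1)] Every positive finite-energy solution of $-\Delta_pV=V^q$ in $\R^n$ is a bubble \cite{DMMS,Ve,Sc}, and $\int U^\ps=S^{n/p}$. Solutions of \eqref{stat} satisfy $\int\varphi^\ps>S^{n/p}$, and there are none if $\Omega$ is star-shaped \cite{GV}.

\item[(K2)] Let $z_j\ge0$ be bounded in $W_0^{1,p}(\Omega)$, with $\Delta_pz_j+z_j^q\to0$ in $W^{-1,p'}$. Along a subsequence, $\|z_j-\varphi-\sum_{i=1}^kU_{a_{ij},\mu_{ij}}\|_\ps\to0$ and $\int z_j^\ps\to\int\varphi^\ps+kS^{n/p}$. Here $k\ge0$, $d(a_{ij})/\mu_{ij}\to\infty$, and $\varphi$ is zero or solves \eqref{stat} \cite{MW}.

\item[(K3)] Let $0<z\in W^{1,p}_0(\Omega)$ solve $-\Delta_pz=Kz^q$ with $0\le K\le2$. There is $\ep_0>0$ such that $\int_{B_{2r}(x)\cap\Omega}z^\ps\le\ep_0$ implies $z\le Cr^{-\alpha}$ in $B_r(x)\cap\Omega$. If $z\le Cr^{-\alpha}$ in $B_r(x)\subset\Omega$, then $\sup z\le C'\inf z$ on $B_{r/2}(x)$. The weak Harnack inequality holds for $z$ \cite{Se,Tr}. Bounded solutions of $\Delta_pz\in L^\infty$ satisfy $C^{1,\vartheta}$ estimates, in the interior and up to smooth boundary portions where they vanish \cite{To,Li}. Positive supersolutions satisfy Hopf's lemma \cite{Va}.

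\item[(K4)] If $z\in W_0^{1,p}(\Omega)$ and $-\Delta_pz=f\ge0$, then \cite{KM,PV}
\[
\int_{B_r(x)}f\le Cr^{n-p}z(x)^{p-1}\quad\Big(r\le\frac{d(x)}6\Big),\qquad z(x)\le C\int_0^\infty\Big(r^{p-n}\!\int_{B_r(x)\cap\Omega}f\Big)^{\frac1{p-1}}\frac{dr}r .
\]
For $f=U_{a,\mu}^q$ a direct computation bounds the last integral by $CU_{a,\mu}(x)$.

\item[(K5)] Suppose that $\partial_sW^q=\Delta_pW+bW^q$ and $L^{-1}\le W\le L$ in $B_1\times(-1,0]$, with a constant $|b|\le L$. Then $W$ and $\nabla W$ are bounded and H\"older continuous in $B_{1/2}\times(-\frac12,0]$, with bounds depending only on $n,p,L$. Indeed, $b$ is removed by a factor and a change of time, $W^q$ is H\"older continuous by \cite{DB}, and the Schauder estimates of \cite{BDGLS} apply for all $p>1$; see also \cite{KMN1}.
\end{enumerate}

\subsection{Green Functions}

\begin{lem}\label{lem:Green}
\textup{(a)} Let $G$ be $p$-harmonic in $D\setminus\{0\}$, where $D\ni0$ is a domain, and let $G-\Gamma$ be bounded near $0$. Then $G-\Gamma$ has a limit $-h$ at $0$. In each punctured ball $B_r\setminus\{0\}$ with $B_r\Subset D$, it lies between its extreme values on $\partial B_r$. Suppose $G\not\equiv\Gamma$. Then $G\ge\Gamma$ implies $h<0$, and $G\le\Gamma$ implies $h>0$.

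\textup{(b)} The function $G_{\bM,\ba}$ exists and is unique. It and the numbers $H_i$ depend continuously on $(\bM,\ba)$. Moreover, $H_i(\theta\bM,\ba)=\theta^{-1/(p-1)}H_i(\bM,\ba)$, and
\begin{equation}\label{coop}
H_i(\bM,\ba)\le H_i(\bM',\ba)\qquad\text{if }\bM\le\bM'\text{ and }M_i=M_i'.
\end{equation}
\end{lem}

\begin{proof}
These facts go back to \cite{KV}; see also \cite{AE}. For (a), the difference $G-\Gamma$ solves a linear equation in divergence form whose matrix has eigenvalues comparable to $(|\nabla G|+|\nabla\Gamma|)^{p-2}$. Near $0$ we have $|\nabla G|\le C|\nabla\Gamma|$, so Harnack's inequality holds uniformly on small spheres. With the maximum principle this gives the limit. The bounds follow by comparison with $(1\pm\eta)\Gamma+\text{const}$. The signs follow from the strong maximum principle, because $\nabla\Gamma\ne0$.

For (b), solve $-\Delta_pz=\sum_iM_i^{-1}\mu^{-\alpha}U_{a_i,\mu}^q$ in $W^{1,p}_0(\Omega)$ and let $\mu\to0$. By (K4) we get a limit $G\le C\sum_iM_i^{-1/(p-1)}\Gamma(\cdot-a_i)$. Its flux at $a_i$ is that of $M_i^{-1/(p-1)}\Gamma$. By \cite[Theorem 1.1]{KV} the difference of these two functions is bounded near $a_i$, and (a) gives \eqref{Green}. Comparing one solution with $(1+\eta)$ times another gives uniqueness, and shows that $G_{\bM,\ba}$ decreases when a height increases or a pole is removed. This proves \eqref{coop} and the homogeneity. Continuity follows from the upper bound, uniqueness and (a).
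\end{proof}

\section{Reduction to an Elliptic Equation}\label{sec:elliptic}

The next lemma turns an integral bound by an almost $p$-superharmonic function into a pointwise bound. Its proof is given in Appendix~\ref{app:DG}.

\begin{lem}\label{lem:DG}
Given $K_0\ge1$ and $\eta\in(0,1)$, there is $\delta=\delta(n,p,K_0,\eta)>0$ with the following property. Let $0\le f\in L^p(-1,0;W_0^{1,p}(\Omega))$ be bounded with $\partial_tf^q\in L^1$, and let $0\le z\in W^{1,p}(\Omega)$. Suppose that
\[
\partial_tf^q-\Delta_pf\le K_0f^q,\qquad-\Delta_pz\ge-K_0z^q,\qquad\|z\|_\ps+\|\nabla z\|_p+\|\nabla f\|_{L^p(\Omega\times(-1,0))}\le K_0 .
\]
If $\int_{-1}^0\int_\Omega(f-z)_+^\ps\le\delta$, then $f\le(1+\eta)z$ a.e.\ in $\Omega\times(-\frac12,0)$.
\end{lem}

Let $z(\tau)\in W_0^{1,p}(\Omega)$ be the solution of $-\Delta_pz(\tau)=w(\tau)^q$.

\begin{prop}\label{prop:elliptic}
For every $T>0$,
\begin{equation}\label{slow}
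\lim_{\tau\to\infty}\ \sup_{|s|\le T}\Big\|\frac{w(\tau+s)}{z(\tau)}-1\Big\|_\infty=0 .
\end{equation}
In particular $-\Delta_pz=Kz^q$, where $K=(w/z)^q\to1$ uniformly in $\Omega$ as $\tau\to\infty$.
\end{prop}

\begin{proof}
By \eqref{diss}, $\|w(\tau+s)-w(\tau)\|_\ps\to0$ uniformly for $|s|\le T+1$. Write $z=z(\tau)$. Testing \eqref{weq} with $z$, and the equation of $z$ with $w(\tau+s)$, we get
\[
\int_0^1\!\!\int\cA(\nabla w(\tau+s))\cdot\nabla z\,dx\,ds=\|\nabla z\|_p^p+o(1),\qquad\int\cA(\nabla z)\cdot\nabla w(\tau+s)=\cV_\infty+o(1).
\]
Since $\|\nabla w\|_p^p\to\cV_\infty$, it follows that
\[
\int_0^1\!\!\int\big(\cA(\nabla w(\tau+s))-\cA(\nabla z)\big)\cdot\nabla\big(w(\tau+s)-z\big)\,dx\,ds\to0 .
\]
By \eqref{alg} and the Sobolev inequality, $\|w(\tau+s)-z\|_\ps\to0$ uniformly for $|s|\le T+1$. Lemma~\ref{lem:DG}, applied to time translates of $w$, gives $w(\tau+s)\le(1+o(1))z$ for $|s|\le T$. In particular $-\Delta_pz\le2z^q$. We apply the lemma again with the stationary function $z$ in the role of $f$ and with $w(\tau+s)$ as the comparison function, which \eqref{BC} allows. This gives $z\le(1+o(1))w(\tau+s)$. Both bounds extend from almost every $s$ to every $s$, because $w$ is continuous in $L^\ps$.
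\end{proof}

Fix $\tau_*$ so large that the supremum in \eqref{slow} with $T=1$ is at most $\frac12$, and $\frac12\le K\le2$, for $\tau\ge\tau_*$. By (K5), $w$ is continuous in $\overline\Omega\times[\tau_*,\infty)$ and $\nabla w$ is continuous in the interior. Statement (K2) applies to $z(\tau_j)$ whenever $\tau_j\to\infty$. By \eqref{slow}, the function
\[
\sM(\tau)=\max_\Omega w(\tau)
\]
satisfies $\log\sM(\tau)=o(\tau)$.

\section{Motion of a Single Bubble}\label{sec:bubble}

\subsection{The Equation near a Bubble}

Let $\cJ\phi=\operatorname{div}(D\cA(\nabla U)\nabla\phi)+qU^{q-1}\phi$, and let $\cK$ be the span of $Z_0=\alpha U+y\cdot\nabla U$ and $Z_i=\partial_iU$, $1\le i\le n$. Then $\cJ Z_i=0$ for $0\le i\le n$. By \eqref{gradU}, for every real $\vartheta$,
\begin{equation}\label{JU}
\cJ U^\vartheta=\Big(q-(p-1)\vartheta\big[1+(1-\vartheta)\tfrac{\beta\gamma}n|y|^{p'}\big]\Big)U^{q-1+\vartheta}.
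\end{equation}
In particular $\cJ U=\sigma U^q$ and $\cJ U^{1+1/\alpha}=\alpha^{-1}U^q$.

Call a function \emph{admissible} if it is $C^1$, compactly supported and constant near the origin. Let $\cH$ be the completion of these functions for the norm $(\int|\nabla U|^{p-2}|\nabla\phi|^2)^{1/2}$. By \cite[Propositions 3.2 and 3.6]{FZ}, $\cH$ embeds compactly in $L^2(U^{q-1}dy)$, and the self-adjoint operator $(qU^{q-1})^{-1}\cJ$ has discrete spectrum and kernel $\cK$; see also \cite{FN,PiVa}. Fix $\kappa_0\in(0,\frac14)$ such that no nonzero eigenvalue lies in $[-2\kappa_0,2\kappa_0]$. Put $\theta_0=\min\{\frac12,\frac1\alpha\}$ and $c_\sharp=\frac n{p'}\int U^q$.

In the next two lemmas, $W$ is a continuous solution of $\cP W=0$ and $v=W-U$. They are proved in Appendix~\ref{app:barrier}.

\begin{lem}[Barriers]\label{lem:barrier}
Let $|v|\le U/4$ in $\overline B_\varrho\times[0,1]$, and let $b_-$ and $b_+$ be the minimum and maximum of $v$ on $\partial B_\varrho\times[0,1]$. The following hold, with constants depending only on $n$ and $p$.
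\begin{enumerate}
\item[(a)] If $|v|\le N$ on the parabolic boundary, then $|v|\le CN$ in the cylinder.
\item[(b)] If $|v|\le N$ in the cylinder, then $b_--CNU^{\theta_0}\le v(\cdot,1)\le b_++CNU^{\theta_0}$.
\item[(c)] If $|v|\le N$ in the cylinder and $N,\varrho\le c$, then $|v(\cdot,1)|\le\max|b_\pm|+CN\varrho^{p'}$.
\end{enumerate}
\end{lem}

\begin{lem}[Linearization]\label{lem:lin}
Let $\varrho\ge1$ and $|v|\le\min\{N,U/4\}$ in $B_{4\varrho}\times[0,1]$. Then
\begin{equation}\label{cacc}
\int_0^1\!\!\int_{B_{2\varrho}}(|\nabla U|+|\nabla v|)^{p-2}|\nabla v|^2\le CN^2\varrho^\beta .
\end{equation}
If $\zeta\in C^1_c(B_{2\varrho})$ satisfies $|\zeta|\le U$ and $|\nabla\zeta|\le|\nabla U|$, then for $0\le s_1<s_2\le1$
\begin{equation}\label{linid}
\int W^q\zeta\,\Big|_{s_1}^{s_2}=\int_{s_1}^{s_2}\!\!\int\big(qU^{q-1}v\zeta-D\cA(\nabla U)\nabla v\cdot\nabla\zeta\big)+O(N^2\varrho^\beta).
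\end{equation}
\end{lem}

The following Liouville theorem is proved in Appendix~\ref{app:Liouville}.

\begin{lem}\label{lem:Liouville}
Let $\phi$ solve $qU^{q-1}\partial_s\phi=\cJ\phi$ in $\R^n\times\R$, weakly against admissible functions. Assume that $|\nabla U|^{p-2}|\nabla\phi|^2\in L^1_{\rm loc}(\R^{n+1})$ and that $|\phi+h|\le Ce^{2\kappa_0|s|}U^{\theta_0}$ for a constant $h$. Then
\[
\phi(s)=\phi(0)+\alpha^{-1}c_*h\,s\,Z_0,\qquad\ps\int U^q\phi(s)=c_\sharp h .
\]
If $h=0$, then $\phi(0)\in\cK$.
\end{lem}

\subsection{Necks}

Choose $\xi_0,\dots,\xi_n\in C_c^\infty(B_1)$ such that the matrix $(\int\xi_lU^{\ps/2-1}Z_i)$ is invertible. We say that $U_{a,\mu}$ is \emph{fitted} to a function $f\ge0$ if
\begin{equation}\label{fit}
\int\Big(\big(\mu^\alpha f(a+\mu y)\big)^{\ps/2}-U(y)^{\ps/2}\Big)\xi_l(y)\,dy=0,\qquad0\le l\le n .
\end{equation}
The left side is smooth in $(a,\mu)$ and affine in $f^{\ps/2}\in L^2$. By the implicit function theorem, if $f^{\ps/2}$ is close to $U^{\ps/2}$ in $L^2(B_2)$, there is a unique fitted bubble with $(a,\mu)$ near $(0,1)$. Its parameters are smooth, hence Lipschitz, functions of $f^{\ps/2}\in L^2(B_2)$. The same holds near any other bubble after rescaling. Fix $\eta_0\in(0,\frac18]$ so small that $U$ is the only bubble $V$ with $|V-U|\le\eta_0U$ to which $U$ is fitted.

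Given $\tau$, $a$ and $\mu$, write
\[
\tw(y,s)=\mu^\alpha w(a+\mu y,\tau+s),\qquad\tz(y)=\mu^\alpha z(a+\mu y,\tau).
\]
Because $q$ is critical, $\cP\tw=0$ with no change of time scale.

\begin{dfn}
A \emph{neck} is a quadruple $\fn=(\tau,a,\mu,\Lambda)$, with $\tau\ge\tau_*$ and $\Lambda\ge2$, such that $U_{a,\mu}$ is fitted to $w(\tau)$, $B_{\Lambda\mu}(a)\subset\Omega$, and $|\tw(\cdot,0)-U|\le\eta_0U$ in $B_\Lambda$. It is \emph{maximal} if $\Lambda$ cannot be increased. Its \emph{error} is $N(\fn)=\sup_{B_\Lambda}|\tw(\cdot,0)-U|$. A \emph{neck sequence} is a sequence of necks with $\tau_j\to\infty$ and $\Lambda_j\to\infty$. For such a sequence we put $\ep_j=\Lambda_j^{-\beta}$.
\end{dfn}

\begin{lem}\label{lem:rough}
There is $C_0=C_0(n,p)$ such that the following hold for all $\eta,T>0$.
\begin{enumerate}
\item[(a)] If $L_j=d(a_j)/\mu_j\to\infty$ and $\tz_j\to U$ locally uniformly, then $\tz_j\ge(1-\eta)U-C_0L_j^{-\beta}$ in $B_{L_j}$ for large $j$.
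\item[(b)] For a neck sequence, $\tz_j\to U$ locally uniformly, and $|\tw_j-U|\le\eta U+C_0\ep_j$ in $B_{\Lambda_j}\times[-T,T]$ for large $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $L$ with $U>(1-\eta)\Gamma$ on $\partial B_L$. Compare the supersolution $\tz_j$ with $(1-\eta)\Gamma-\Gamma(L_j)$ in $B_{L_j}\setminus B_L$, and use $\Gamma\ge U$.

(b) We have $\tz_j\le2U$ in $B_{\Lambda_j}$. By (K1) and (K3), every limit of $\tz_j$ is a bubble, and by the choice of $\eta_0$ it is $U$. For $b\ge1$ the function $F=(b+\gamma|y|^{p'})^{-\alpha}\le U$ satisfies $-\Delta_pF=bF^q$ and $F/U\to1$ at infinity. Take $b=2^{q+2}$. For large $L$ we then have $-\Delta_pF\ge2(2U)^q\ge-\Delta_p\tz_j$ in $B_{\Lambda_j}\setminus B_L$, and $(1+\eta)F>U$ on $\partial B_L$. Comparison gives $\tz_j\le(1+\eta)F+2U(\Lambda_j)$ there. Now use (a) and \eqref{slow}.
\end{proof}

We record two consequences for a neck sequence. First, for bounded $s$ and large $j$ there is a bubble fitted to $w(\tau_j+s)$ whose parameters satisfy $\mu_j(s)/\mu_j\to1$ and $|a_j(s)-a_j|/\mu_j\to0$. For a small constant $r_*=r_*(n,p)$,
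\[
\fn_j(s)=\big(\tau_j+s,\ a_j(s),\ \mu_j(s),\ r_*\Lambda_j\big)
\]
is then a neck. Second, the functions $g_j(y)=\ep_j^{-1}\tz_j(\Lambda_jy)$ solve
\begin{equation}\label{geq}
-\Delta_pg_j=K\Lambda_j^{-p'}g_j^q .
\end{equation}
Along a subsequence they converge locally uniformly in $B_1\setminus\{0\}$ to a $p$-harmonic function $G$ with $|G-\Gamma|\le C_0$. We always pass to such a subsequence, and call the number $h$ of Lemma~\ref{lem:Green}(a) the \emph{Robin constant} of the sequence.

\begin{lem}\label{lem:limit}
Consider a neck sequence and numbers $\omega_j\ge\ep_j$ with $\omega_j\to0$ and $\ep_j/\omega_j\to\ell$. Suppose that there is $C_1$ such that, for every $T$ and all large $j$,
\[
N(\fn_j(s))\le C_1\omega_je^{\kappa_0|s|}\qquad\text{for }|s|\le T .
\]
Then $\phi_j=(\tw_j-U)/\omega_j$ satisfies $|\phi_j|\le Ce^{2\kappa_0|s|}$ in $B_{\Lambda_j}\times[-T,T]$ for large $j$, with $C$ independent of $T$. A subsequence converges locally uniformly in $(\R^n\setminus\{0\})\times\R$ to a function $\phi$ that satisfies the hypotheses of Lemma~\ref{lem:Liouville} with the constant $\ell h$. Moreover, $\int\xi_lU^{\ps/2-1}\phi(0)=0$ for all $l$.
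\end{lem}

\begin{proof}
Let $V_{j,s}$ be the bubble of $\fn_j(s)$, written in the coordinates of $\fn_j$, so that $V_{j,0}=U$. Apply Lemma~\ref{lem:barrier}(a) in the neck $\fn_j(s)$; the lateral values there are $O(\ep_j)$. We obtain
\[
|\tw_j(s')-V_{j,s}|\le C\omega_je^{\kappa_0|s|}\qquad\text{in }B_{r_*\Lambda_j/2},\quad s\le s'\le s+1 .
\]
Since the fit is Lipschitz, $\|V_{j,s'}-V_{j,s}\|_\infty$ satisfies the same bound. Summing over unit steps bounds $\phi_j$ in $B_{r_*\Lambda_j/2}$. In the rest of $B_{\Lambda_j}$ we have $|\tw_j-U|\le U/4\le C\ep_j$.

By (K5), $\nabla\tw_j\to\nabla U$ locally uniformly. Put $v=\tw_j-U$ and $Y=\tw_j^q-U^q$. Then $\nabla v=\frac1q\tw_j^{1-q}\nabla Y+\mathbf b\,Y$ with $\mathbf b$ locally bounded, and
\[
\partial_sY=\operatorname{div}\big(A_j(\tfrac1q\tw_j^{1-q}\nabla Y+\mathbf b\,Y)\big)+Y,\qquad A_j=\int_0^1D\cA(\nabla U+\theta\nabla v)\,d\theta .
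\]
Away from the origin this equation is uniformly parabolic. The De Giorgi--Nash--Moser estimate therefore gives a convergent subsequence of $\phi_j$. Estimate \eqref{cacc} and lower semicontinuity give the local energy bound for $\phi$. Dividing \eqref{linid} by $\omega_j$, with $\zeta$ a multiple of an admissible function, gives the equation. Dividing \eqref{fit} by $\omega_j$ gives the orthogonality.

Finally, by \eqref{slow}, $\phi_j(\Lambda_jy,s)\to\ell(G-\Gamma)(y)$ locally uniformly for $0<|y|<1$. Lemma~\ref{lem:barrier}(b) with $\varrho=r\Lambda_j$ gives
\[
|\phi+\ell h|\le\ell\max_{\partial B_r}|G-\Gamma+h|+Ce^{2\kappa_0|s|}U^{\theta_0}.
\]
Let $r\to0$.
\end{proof}

\subsection{The Sharp Estimate and the Law of Motion}

\begin{prop}\label{prop:sharp}
There is $C_*$ such that $N(\fn)\le C_*\Lambda^{-\beta}$ for every neck.
\end{prop}

\begin{proof}
Suppose that $\Xi(\fn)=N(\fn)\Lambda^\beta$ is unbounded, and take necks $\fn_j'$ at times $\tau_j'$ with $\Xi(\fn_j')\to\infty$. Every neck satisfies $\Xi\le\Lambda^\beta\le C\sM(\tau)^{p'}\le Ce^{\kappa_0\tau/2}$. So $\Xi(\fn)e^{-\kappa_0|\tau-\tau_j'|}$ has a finite supremum over all necks. Let $\fn_j$ attain half of it. Then $\Xi(\fn_j)\to\infty$, so $(\fn_j)$ is a neck sequence, and
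\[
\Xi(\fn)\le2\,\Xi(\fn_j)\,e^{\kappa_0|\tau-\tau_j|}\qquad\text{for every neck }\fn .
\]
Lemma~\ref{lem:rough}(b) shows that $\omega_j=N(\fn_j)\to0$. Hence Lemma~\ref{lem:limit} applies with $\ell=0$. By Lemma~\ref{lem:Liouville} the limit $\phi$ is a stationary element of $\cK$, and by the orthogonality it is zero.

Now apply Lemma~\ref{lem:barrier} on the time interval $[-1,0]$. Part (b) with $\varrho=\Lambda_j$ gives $|\phi_j(\cdot,0)|\le CU^{\theta_0}+o(1)$. Part (c) gives $|\phi_j(\cdot,0)|\le Cr^{p'}+o(1)$ in $B_r$ for small $r$. Together with the convergence on annuli, this shows that $\sup_{B_{\Lambda_j}}|\phi_j(\cdot,0)|\to0$. But this supremum equals $1$.
\end{proof}

\begin{prop}[Law of motion]\label{prop:law}
For a neck sequence with Robin constant $h$, put $M_j(s)=\mu_j(s)^{-\alpha}$. Along a subsequence, locally uniformly in $s$,
\begin{gather}
\log\frac{M_j(s)}{M_j(0)}=\ep_j\big(c_*hs+o(1)\big),\qquad|a_j(s)-a_j|=o(\mu_j\ep_j),\label{law}\\
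\int_{B_{\Lambda_j\mu_j/2}(a_j)}w(\tau_j)^\ps=S^{n/p}+\ep_j\big(c_\sharp h+o(1)\big).\label{lawvol}
\end{gather}
Moreover $|\tw_j-U|\le C\ep_j$ in $B_{\Lambda_j}\times[-1,1]$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:sharp}, Lemma~\ref{lem:limit} applies with $\omega_j=\ep_j$. Lemma~\ref{lem:Liouville} gives $\phi(s)=\phi(0)+\alpha^{-1}c_*hsZ_0$. The differential of the fit at $U$ annihilates $\phi(0)$, and $Z_0$ is the derivative of $U_{0,\mu}$ with respect to $-\log\mu$ at $\mu=1$. This gives \eqref{law}. For \eqref{lawvol}, note that $\ep_j^{-1}|\tw_j^\ps-U^\ps|\le CU^q$ in $B_{\Lambda_j}$ and $\int_{|y|>\Lambda_j/2}U^\ps=o(\ep_j)$. Then use dominated convergence and Lemma~\ref{lem:Liouville}.
\end{proof}

The next lemma says that a bubble of nearly maximal height loses height when its neck ends well before the boundary.

\begin{lem}\label{lem:sign}
Consider a sequence of maximal necks with $\tau_j,\Lambda_j\to\infty$. If $\sM(\tau_j)\le C\mu_j^{-\alpha}$ and $\Lambda_j\mu_j/d(a_j)\to0$, then $h<0$.
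\end{lem}

\begin{proof}
Lemma~\ref{lem:rough}(a) gives $G\ge\Gamma$. By Lemma~\ref{lem:Green}(a) it suffices to show that $G\not\equiv\Gamma$. By maximality there are unit vectors $y_j\to y_0$ with $|\tw_j(\cdot,0)/U-1|=\eta_0$ at $\Lambda_jy_j$. In particular $g_j(y_j)\le C$. Since $\tz_j\le C$, (K4) gives
\[
\int_{B_{2r\Lambda_j}(\Lambda_jy_j)}\tz_j^\ps\le C\int_{B_{2r\Lambda_j}(\Lambda_jy_j)}\tz_j^q\le C(r\Lambda_j)^{n-p}\ep_j^{p-1}=Cr^{n-p}.
\]
Fix $r$ so small that the right side is below $\ep_0$. By (K3), $g_j$ is bounded in $B_{r/2}(y_j)$, and by \eqref{geq} it is equi-Lipschitz near $y_0$. Hence $G$ is continuous up to $y_0$, with $|G(y_0)/\Gamma(y_0)-1|=\eta_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

Assume \eqref{tight}. By (K3) there is $\delta_0>0$ such that $z(\tau)\le C$ in $\{d\le3\delta_0\}$ for all large $\tau$. We may assume that $\Omega'=\{d\ge\delta_0\}$ is connected. Put
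\[
\Theta(\tau)=\sM(\tau)\int_{\Omega'}w(\tau)^q\,dx .
\]
Call a sequence $\tau_j\to\infty$ \emph{balanced} if $\sM(\tau_j)\to\infty$ and $\Theta(\tau_j)$ is bounded. We first describe balanced sequences, and then prove that $\Theta$ is bounded.

\begin{prop}\label{prop:balanced}
Let $(\tau_j)$ be balanced. Then $\cV_\infty=kS^{n/p}$ for some $k\ge1$. For large $j$ there are $k$ bubbles $V_i=U_{a_i,\mu_i}$ fitted to $w(\tau_j)$, with heights $M_i\approx\sM=\sM(\tau_j)$, such that $w(\tau_j)/P_{\bM,\ba}\to1$ uniformly in $\Omega$. They satisfy $d(a_i)\ge2\delta_0$ and $|a_i-a_l|\ge c$ for $i\ne l$, and each has a neck with $\Lambda_i\mu_i\ge c$. Furthermore, for bounded $s$,
\begin{gather}
M_i(\tau_j+s)-M_i(\tau_j)=c_*s\,H_i(\bM,\ba)+o\big(\sM^{-\frac1{p-1}}\big),\label{ODE}\\
\sum_{i=1}^k\frac{H_i(\bM,\ba)}{M_i}\ge-o(\sM^{-p'}).\label{positive}
\end{gather}
\end{prop}

\begin{proof}
We may pass to subsequences, and we drop the index $j$.

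\step{1} Apply (K2) to $z(\tau_j)$. Since $\int_{\Omega'}z^q\to0$, we have $\varphi=0$. So $\cV_\infty=kS^{n/p}$ and $\|z-\sum V_i\|_\ps\to0$. The centers lie in $\{d\ge2\delta_0\}$, because $z$ is bounded near $\partial\Omega$. On $B_{\mu_i}(a_i)$ we have $z\ge cM_i$ on a fixed proportion of the ball. Hence $M_i\le C\sM$ and $c/M_i\le\int_{\Omega'}z^q\le C/\sM$, that is, $M_i\approx\sM$.

Rescaled around $V_i$, the functions $z$ are bounded and converge locally uniformly to a bubble, by (K1) and (K3). This limit is also the sum of those $V_l$ that remain at bounded rescaled distance. A sum of two or more bubbles has too large an $L^\ps$ norm. Hence $\sM^{1/\alpha}|a_i-a_l|\to\infty$ for $i\ne l$, and the limit is $U$. We replace each $V_i$ by the nearby fitted bubble.

\step{2} Let $\hat z\in W_0^{1,p}(\Omega)$ solve $-\Delta_p\hat z=(\sum V_i)^q$. The right sides of the equations for $z$ and $\hat z$ differ by $o(1)$ in $L^{\ps/q}$, so $\|z-\hat z\|_\ps\to0$. Lemma~\ref{lem:DG} gives $z\le2\hat z$. Then (K4) gives
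\begin{equation}\label{upper}
w(\tau_j)\le C\sum_iV_i\qquad\text{in }\Omega .
\end{equation}
It follows that
\begin{equation}\label{Theta}
\sM=(1+o(1))\max_iM_i,\qquad\Theta=(1+o(1))\sum_i\frac{\sM}{M_i}\int U^q .
\end{equation}

\step{3} Take the maximal neck of each $V_i$, with parameters $\Lambda_i\to\infty$ and $\ep_i=\Lambda_i^{-\beta}$, and with Robin constant $h_i$. Put $\rho_i=\Lambda_i\mu_i$. Since $w(a_l)/V_i(a_l)\to\infty$ for $l\ne i$, we have $\rho_i\le|a_i-a_l|$. So the balls $B_{\rho_i/2}(a_i)$ are disjoint. By \eqref{upper}, the integral of $w^\ps$ outside them is $o(\max\ep_i)$. Thus \eqref{volume} and \eqref{lawvol} give
\begin{equation}\label{sumh}
0\le\cV(\tau_j)-\cV_\infty=c_\sharp\sum_i\ep_ih_i+o(\max_i\ep_i).
\end{equation}
Suppose that $\min\rho_i\to0$. As the scales are comparable, each index with $\ep_i\approx\max_l\ep_l$ has $\rho_i\to0$. By Lemma~\ref{lem:sign} each such index has $h_i<0$, which contradicts \eqref{sumh}. Hence $\rho_i\ge c$, and the centers are separated.

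\step{4} Let $a_i\to a_i^0$ and $M_i/\sM\to M_i^0$. By \eqref{upper} and (K3), $\sM^{1/(p-1)}z$ converges in $C^1_{\rm loc}(\overline\Omega\setminus\{a_i^0\})$ to a $p$-harmonic function. By Lemmas~\ref{lem:rough}(b) and~\ref{lem:Green}, this function is $G_{\bM^0,\ba^0}$. Undoing the scaling in the definition of $h_i$, we find
\[
M_i\ep_ih_i=H_i(\bM,\ba)+o(\sM^{-1/(p-1)}).
\]
Now \eqref{ODE} follows from \eqref{law}, and \eqref{positive} from \eqref{sumh}. In $B_r(a_i)$, both $w/V_i$ and $P_{\bM,\ba}/V_i$ equal $1+O(r^\beta)+o(1)$, by Lemmas~\ref{lem:rough}(b) and~\ref{lem:Green}(a). Outside these balls, $w/P_{\bM,\ba}\to1$ uniformly by the $C^1$ convergence, Hopf's lemma and \eqref{slow}. Letting $r\to0$ completes the proof.
\end{proof}

By the local uniqueness of the fit, these $k$ bubbles are determined by $w(\tau_j)$ up to their order, and they can be continued in time.

\begin{prop}\label{prop:trap}
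The function $\Theta$ is bounded on $[\tau_*,\infty)$.
\end{prop}

\begin{proof}
\step{1} \emph{Record times are balanced.} Let $\tau_j\to\infty$ and $\sM(\tau_j)\to\infty$. Suppose that, for each $s>0$, we have $\sM(\tau_j-s)\le\sM(\tau_j)$ for large $j$. Rescale around a maximum point of $w(\tau_j)$, which lies in $\{d\ge3\delta_0\}$. By (K1) and (K3) the limit is $U$. Fit a bubble and take its maximal neck. Proposition~\ref{prop:sharp} gives
\[
\sM(\tau_j)\le M_j(0)(1+C\ep_j),\qquad\sM(\tau_j-s)\ge M_j(-s)(1-C\ep_j),
\]
with $C$ independent of $s$. By \eqref{law}, $-c_*hs\le2C$ for every $s>0$. So $h\ge0$, and Lemma~\ref{lem:sign} shows that $\Lambda_j\mu_j\ge c$. At some point $x_j\in\Omega'$ we therefore have $z(x_j,\tau_j)\le C\sM(\tau_j)^{-1/(p-1)}$. Cover $\Omega'$ by a chain of balls of fixed size. By the weak Harnack inequality, the infimum of $z$ on each ball is at most $Cz(x_j,\tau_j)$. By (K4), $\int_{\Omega'}w(\tau_j)^q\le C/\sM(\tau_j)$. Hence $(\tau_j)$ is balanced.

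\step{2} \emph{A much higher bubble loses height.} There is $L_0$, depending only on $n,p,\Omega,\delta_0$, such that
\begin{equation}\label{fall}
H_i(\bM,\ba)\le-M_i^{-1/(p-1)}
\end{equation}
whenever all poles lie in $\{d\ge2\delta_0\}$ and $M_i\ge L_0M_l$ for some $l$. Indeed, comparison with the Green function of the single pole $a_l$ gives $G_{\bM,\ba}\ge c_1M_l^{-1/(p-1)}$ in $\Omega'$. Comparison in $B_{\delta_0}(a_i)$ then gives
\[
G_{\bM,\ba}\ge M_i^{-\frac1{p-1}}\big(\Gamma(\cdot-a_i)-\Gamma(\delta_0)\big)+c_1M_l^{-\frac1{p-1}} .
\]
This implies \eqref{fall} if $c_1L_0^{1/(p-1)}\ge\Gamma(\delta_0)+1$.

\step{3} \emph{Trapping.} Suppose that $\Theta(\tau_j'')\to\infty$. Then $\sM(\tau_j'')\to\infty$ and $\tau_j''\to\infty$. Let $\tau_j^0$ be the last time before $\tau_j''$ at which $\sM=\sM(\tau_j'')^{1/2}$. Let $\tau_j\le\tau_j''$ be the first time after $\tau_j^0$ at which $\sM=\sM(\tau_j'')$. By \eqref{slow}, $\tau_j-\tau_j^0\to\infty$. So $(\tau_j)$ is balanced by Step~1, and $\sM\to\infty$ uniformly on $[\tau_j,\tau_j''+1]$.

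Fix a large number $L$, and let $\tau_j^\sharp$ be the first time in $\tau_j+\mathbb N$ at which $\Theta>L$. By \eqref{slow}, $\tau_j^\sharp\le\tau_j''+1$ and $\Theta\le2L$ on $[\tau_j,\tau_j^\sharp]$. Every sequence of times taken from these intervals is balanced. Hence, for large $j$, the function
\[
\Phi=\log\max_iM_i-\frac1k\sum_i\log M_i
\]
is defined on $[\tau_j,\tau_j^\sharp]$. Since $\Phi\le\log(\max M_i/\min M_i)\le k\Phi$, \eqref{Theta} gives
\[
\Phi-C_2\le\log\Theta\le k\Phi+C_2,\qquad C_2=C_2(n,p,k).
\]
If $L$ is large enough, then $\Phi(\tau_j^\sharp)\ge\max\{\Phi(\tau_j),\log L_0\}+2$. So there are times $\hat\tau_j$, with $[\hat\tau_j,\hat\tau_j+1]\subset[\tau_j,\tau_j^\sharp]$, such that
\[
\Phi(\hat\tau_j+1)>\Phi(\hat\tau_j)\ge\log L_0+1 .
\]
Pass to a subsequence, and let $I$ be the set of indices with $M_i/\sM\to1$ at the times $\hat\tau_j$. By \eqref{ODE}, \eqref{positive} and \eqref{fall},
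\[
\Phi(\hat\tau_j+1)-\Phi(\hat\tau_j)\le c_*\max_{i\in I}\frac{H_i}{M_i}-\frac{c_*}k\sum_i\frac{H_i}{M_i}+o(\sM^{-p'})\le-\big(c_*-o(1)\big)\sM^{-p'}<0 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[\normalfont\textbf{Proof of Theorem~\ref{thm:general}}]
If $\sM(\tau_j)$ is bounded, then by (K3) a subsequence of $z(\tau_j)$ converges in $C^1(\overline\Omega)$ to a solution of \eqref{stat}. Hopf's lemma and \eqref{slow} give (a). If $\sM(\tau_j)\to\infty$, the sequence is balanced by Proposition~\ref{prop:trap}, and Proposition~\ref{prop:balanced} gives (b).

In the second case the necks have $\ep_i\le C\sM^{-p'}$. By Proposition~\ref{prop:law} and \eqref{upper}, the quantity $\sM(\tau_j+1)^{p'}-\sM(\tau_j)^{p'}$ is then bounded. In the first case it is bounded by \eqref{slow}. So it is bounded along every sequence, and $\sM(\tau)\le C(1+\tau)^{1/p'}$.
\end{proof}

\section{Proof of Theorems~\ref{thm:convex} and~\ref{thm:one}}\label{sec:main}

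\subsection{No Concentration at a Convex Boundary}\label{sec:planes}

\begin{prop}\label{prop:planes}
If $\Omega$ is convex, then \eqref{tight} holds.
\end{prop}

\begin{proof}
Let $\eta>0$ be small, and fix $\tau_0$ with $|w(\tau_0+s)/z(\tau_0)-1|\le\eta$ for $|s|\le1$. The function $z=z(\tau_0)$ lies in $C^1(\overline\Omega)$ and satisfies Hopf's lemma. For $x\in\Omega$ and $r=d(x)$, put
\[
W(y,s)=z(x)^{-1}\,w\big(x+ry,\ \tau_0+r^pz(x)^\sigma s\big).
\]
If $r$ is small, then $W$ is within $2\eta$ of $1+y\cdot\nabla d(x)$ on $B_{1/2}\times(-1,0]$. By (K5) and interpolation, $|\nabla W(0,0)-\nabla d(x)|\le\frac14$ when $\eta$ is small.

For a unit vector $e$, let $\ell_e(x)=x\cdot e-\min_{\overline\Omega}y\cdot e$. Then $d\le\ell_e$ in $\Omega$. Let $r_0$ be the radius of a uniform interior ball condition. If $\ell_e(x)\le2\delta_1\le r_0/2$, the center $x+(r_0-d(x))\nabla d(x)$ of an interior ball has $\ell_e\ge r_0$. Therefore $e\cdot\nabla d(x)\ge1-2\delta_1/r_0$. For a small $\delta_1$ independent of $e$, both $d$ and $w(\tau_0)$ are thus increasing in the direction $e$ in $\Omega\cap\{\ell_e\le2\delta_1\}$.

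Hence, for $\theta\le\delta_1$, the reflection $x\mapsto x^\theta$ in the plane $\{\ell_e=\theta\}$ maps the cap $\Omega\cap\{\ell_e<\theta\}$ into $\Omega$, and $w(x,\tau_0)\le w(x^\theta,\tau_0)$ in the cap. By Lemma~\ref{lem:comp} this inequality persists for all $\tau\ge\tau_0$. By convexity, each boundary point minimizes $x\cdot e$ when $e$ is its inner normal. So $w(\tau)$ is nondecreasing along every inner normal segment of length $\delta_1$. In normal coordinates this gives $\int_{\{d<\delta\}}w^\ps\le C\delta\,\cV/\delta_1$ for $\delta\le\delta_1$.
\end{proof}

Let $\Omega$ be convex. By (K1), alternative (a) of Theorem~\ref{thm:general} is impossible, so $\sM(\tau)\to\infty$. By Proposition~\ref{prop:trap} every sequence $\tau_j\to\infty$ is balanced. Consequently, the conclusions of Proposition~\ref{prop:balanced} hold uniformly for all large $\tau$, with continuous functions $a_i(\tau)$ and $M_i(\tau)$. This proves \eqref{profile}. It remains to show that the centers converge and to find the rates.

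\subsection{Convergence of the Centers}\label{sec:centers}

For large integers $m$, put
\[
e_m=\cE(m)-\cE_\infty,\qquad\delta_m=(e_m-e_{m+1})^{1/2},\qquad\mu=\mu_1(m),\qquad\ep=\mu^\beta\approx\sM(m)^{-p'}.
\]
By \eqref{diss}, $\|w(m+s)^{\ps/2}-w(m)^{\ps/2}\|_2\le C\delta_m$ for $0\le s\le1$. This norm is scale invariant and the fit is Lipschitz. Hence
\begin{equation}\label{move}
\mu^{-1}|a_i(m+s)-a_i(m)|+\Big|\log\frac{\mu_i(m+s)}{\mu_i(m)}\Big|\le C\delta_m .
\end{equation}

\step{1} We show that
\begin{equation}\label{Poh}
\mu^{\beta+1}\le C\delta_m .
\end{equation}
Place the origin in $\Omega$, so that $x\cdot\mathbf n>0$ on $\partial\Omega$ for the outer normal $\mathbf n$. Put
\[
\mathbf T(f)=(x\cdot\nabla f+\alpha f)\cA(\nabla f)-\tfrac1p|\nabla f|^px .
\]
Let $\chi\in C_c^\infty(\Omega)$ equal $1$ on $\Omega'$. For a.e.\ $\tau$, $w(\tau)$ is a $C^1$ solution of $-\Delta_pw=f$ with $f=w^q-\partial_\tau w^q\in L^2_{\rm loc}$. It therefore locally minimizes $\int\frac1p|\nabla w|^p-fw$. Take the inner variation along $\chi x$, and add $\alpha$ times the equation tested with $\chi w$. This gives
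\[
\int\mathbf T(w)\cdot\nabla\chi=-\frac1\ps\int w^\ps x\cdot\nabla\chi-\int\chi\,\partial_\tau w^q\,(x\cdot\nabla w+\alpha w).
\]
Along any sequence of times, a subsequence of $\sM^{1/(p-1)}w$ converges to a Green function $G$ as in Step~4 of Proposition~\ref{prop:balanced}. By (K5) the convergence is in $C^1$ on the support of $\nabla\chi$. The same variation shows that $\mathbf T(G)$ is divergence free away from the poles. So $\sM^{p'}$ times the left side tends to
\[
\int\mathbf T(G)\cdot\nabla\chi=-\frac1{p'}\int_{\partial\Omega}|\nabla G|^p\,x\cdot\mathbf n<0 .
\]
Thus the left side is at most $-c\ep$ for all $\tau\in[m,m+1]$. The first term on the right is $o(\ep)$. Since $z\le C\mu^{-\alpha}$, (K3) and (K5) at scale $\mu$ give $|\nabla w|\le Cw/\mu$ on the support of $\chi$. Integrating over $[m,m+1]$ we obtain
\[
c\ep\le\frac C\mu\int_m^{m+1}\!\!\int w^{\ps/2}|\partial_\tau w^{\ps/2}|\le\frac{C\delta_m}\mu ,
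\]
which is \eqref{Poh}.

\step{2} We show that
\begin{equation}\label{Loj}
e_{m+1}\le C\big(\delta_m+\ep^{1+p/n}\big).
\end{equation}
Let $\tw_i$ be the rescaling of $w$ around the $i$-th bubble at time $m$, and let $v_i=\tw_i-U$. Take necks with $\Lambda_i\approx1/\mu$ whose balls are disjoint. By Proposition~\ref{prop:law}, $|v_i|\le C\ep$ in $B_{\Lambda_i}\times[0,1]$. Put $\varrho=\ep^{-(p-1)/n}$, so that $\ep\varrho^\beta=\varrho^{-p'}=\ep^{p/n}$ and $\varrho=o(\Lambda_i)$. Let $\chi$ now be a radial cutoff between $B_\varrho$ and $B_{2\varrho}$. We have $\int_{B_{2\varrho}}U^{q-1}\le C\varrho^\beta$ and $\int_{|y|>\varrho}U^q\le C\varrho^{-p'}$. With \eqref{upper}, these bounds give
\begin{equation}\label{volexp}
\cV(m+s)-\cV_\infty=\ps\sum_i\int\chi U^qv_i(s)+O(\ep^{1+p/n}),\qquad0\le s\le1 .
\end{equation}
Apply \eqref{linid} to a fixed multiple of $\zeta=\chi U^{1+1/\alpha}$. By \eqref{JU}, $\cJ\zeta=\alpha^{-1}\chi U^q+E$, where $E$ is supported in $B_{2\varrho}\setminus B_\varrho$ and $\|E\|_1\le C\varrho^{-p'}$. The field $D\cA(\nabla U)\nabla\zeta$ is Lipschitz, so we may integrate by parts. We get
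\[
\frac1\alpha\int_0^1\!\!\int\chi U^qv_i=\int\tw_i^q\zeta\,\Big|_0^1+O(\ep^{1+p/n}).
\]
By the Cauchy--Schwarz inequality, the first term on the right is at most $C\delta_m\|U^{\ps/2-1}\zeta\|_2\le C\delta_m$ in absolute value. On the other hand, \eqref{volume} gives $\int_0^1(\cV(m+s)-\cV_\infty)\,ds\ge c\,e_{m+1}$. Integrating \eqref{volexp} in $s$ proves \eqref{Loj}.

\step{3} Put $b=\frac\beta{\beta+1}=\frac{n-p}{n-1}$ and $b'=\min\{1,(1+\frac pn)b\}$, so that $b'>b$. By \eqref{Poh}, $\ep\le C\delta_m^b$ and $\mu\le C\delta_m^{1-b}$. By \eqref{Loj}, $e_m=e_{m+1}+\delta_m^2\le C\delta_m^{b'}$. Therefore
\[
\sum_m\mu_1(m)\,\delta_m\le C\sum_m\delta_m^{2-b}\le C\sum_m(e_m-e_{m+1})\,e_m^{-b/b'}<\infty .
\]
By \eqref{move}, each $a_i(\tau)$ converges. The limits $a_i^\infty$ are distinct interior points by Proposition~\ref{prop:balanced}.

\step{4} The inequality $e_m-e_{m+1}\ge c\,e_m^{2/b'}$ gives $e_m\le Cm^{-b'/(2-b')}$. Since $\mu^{\beta+1}\le Ce_m^{1/2}$, we obtain $\sM(\tau)\ge c\tau^\nu$ with $\nu=\nu(n,p)>0$.

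If $n\ge p^2$, then $b'=1$ and $e_m\le C/m$. By the Cauchy--Schwarz inequality, $\sum_{l=m}^{2m}\delta_l\le C$. By \eqref{move}, $\mu_1(l)\approx\mu_1(m)$ for $m\le l\le2m$. Summing \eqref{Poh} over this range gives $m\,\mu_1(m)^{\beta+1}\le C$. This is the lower bound with $\nu=\alpha/(\beta+1)=\frac{(n-p)(p-1)}{p(n-1)}$.

\subsection{The Rates}\label{sec:rates}

Put $F_i(X)=c_*H_i(X,\ba^\infty)$, $\overline M_i(\tau)=\int_\tau^{\tau+1}M_i$ and $X_i=\tau^{-1/p'}\overline M_i$. By \eqref{ODE} and Lemma~\ref{lem:Green}(b),
\begin{equation}\label{Xeq}
\overline M_i'=F_i(\overline\bM)+o\big(\sM^{-\frac1{p-1}}\big),\qquad\tau X_i'=F_i(X)-\frac{X_i}{p'}+o\big(|X|^{-\frac1{p-1}}\big).
\end{equation}
Let $X_i^+$ and $X_i^-$ be the upper and lower limits of $X_i$. They are finite by Theorem~\ref{thm:general}. Since the heights are comparable, each of the vectors $X^\pm$ is either zero or positive in every component.

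Suppose that $X^+>0$. For each $i$ there are times $\tau_j\to\infty$ with $X_i\to X_i^+$ and $\tau X_i'\to0$. Along a subsequence $X\to Y$, where $0<Y\le X^+$. By \eqref{Xeq} and \eqref{coop},
\begin{equation}\label{sub}
X_i^+/p'=F_i(Y)\le F_i(X^+).
\end{equation}
So the hypothesis of (i) holds with $\bM=X^+$. If that hypothesis fails, then $X^+=0$. Together with Step~4 above and $\mathcal R>0$, this proves (ii).

Now let $F_i(\mathbf B)>0$ for all $i$, and put $r(\tau)=\min_i\overline M_i/B_i$. At a minimizing index, \eqref{coop} gives $F_i(\overline\bM)\ge r^{-1/(p-1)}F_i(\mathbf B)$. Hence $r'\ge c\,r^{-1/(p-1)}$ for a.e.\ large $\tau$, and $X^->0$. The argument for \eqref{sub} also gives $F_i(X^-)\le X_i^-/p'$. Let $\theta=\max_iX_i^+/X_i^-$, and let $i$ attain this maximum. Then $X^+\le\theta X^-$ with equality in the $i$-th component, so
\[
\frac{X_i^+}{p'}\le F_i(X^+)\le\theta^{-\frac1{p-1}}F_i(X^-)\le\theta^{-\frac1{p-1}}\frac{X_i^-}{p'} .
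\]
Thus $\theta^{p'}\le1$, and $X^+=X^-=\mathbf A$ solves $A_i=p'F_i(\mathbf A)$. The same chain of inequalities shows that this system has only one positive solution. Since $\tau/t\to\lambda_\infty$, this proves (i) and completes the proof of Theorem~\ref{thm:convex}.\qed

\subsection{Proof of Theorem~\ref{thm:one}}

Suppose that $S^{n/p}<\cV_\infty<2S^{n/p}$. By (K1), no decomposition (K2) of $z(\tau_j)$ contains a bubble. So $z(\tau)$ is precompact in $L^\ps$, and by (K3) it is bounded. Theorem~\ref{thm:general}(a) gives the conclusion.

Suppose that $\cV_\infty=S^{n/p}$. Then every decomposition consists of one bubble. So for large $\tau$ there is a fitted bubble, with continuous parameters $a(\tau)$ and $\mu(\tau)$, such that
\[
\|z(\tau)-U_{a,\mu}\|_\ps\to0,\qquad L(\tau)=d(a)/\mu\to\infty .
\]
Lemma~\ref{lem:DG} gives $z\le(1+o(1))U_{a,\mu}$ in $\Omega$. Hence $\tz\to U$ locally uniformly. By Lemma~\ref{lem:rough}(a), $(\tau,a,\mu,r_*L)$ is a neck for large $\tau$, if $r_*$ is small enough.

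Along any sequence of times, a subsequence of the domains $(\Omega-a)/(r_*d(a))$ converges to a half-space or to a similar copy of $\Omega$. By \eqref{geq} and (K3), the limit $G$ of $g_j$ is $p$-harmonic in this whole domain minus the origin. It vanishes on the boundary and satisfies $G\le\Gamma$. By Lemma~\ref{lem:Green}(a), $h>0$. Proposition~\ref{prop:law} therefore gives, for large $\tau$ and $0\le s\le1$,
\[
\log\frac{\mu(\tau)}{\mu(\tau+1)}\approx L^{-\beta},\qquad|a(\tau+s)-a(\tau)|\le C\,d(a)\,L^{-\beta-1}.
\]
It follows that $L(\tau+1)^\beta-L(\tau)^\beta\ge c$, so $\sum_mL(m)^{-\beta-1}<\infty$. Hence $d(a(\tau))$ is bounded below and $a(\tau)$ converges to a point of $\Omega$. In particular \eqref{tight} holds, so Section~\ref{sec:general} applies with $k=1$. Section~\ref{sec:rates} used convexity only through the convergence of the centers. It gives $A_1^{p'}=p'c_*\mathcal R(a_1^\infty)$, which is \eqref{rate1}.\qed

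\appendix

\section{De Giorgi Iteration Relative to a Supersolution}\label{app:DG}

\begin{proof}[\normalfont\textbf{Proof of Lemma~\ref{lem:DG}}]
Here constants depend only on $n,p,K_0,\eta$. Put
\[
k_j=1+\eta(1-2^{-j}),\qquad t_j=-\tfrac12-2^{-j-1},\qquad g_j=(f-k_jz)_+,
\]
\[
Y_j=\int_{t_j}^0\!\int_{\{g_j>0\}}f^\ps,\qquad D_j=\int_{t_{j+1}}^0\!\int|\nabla g_j|^p .
\]
On $\{g_{j+1}>0\}$ we have $z\le f\le C2^jg_j$. In particular $Y_1\le C\delta$.

Subtract the inequality for $k_jz$ from that for $f$, and test with $g_j$ times a cutoff in time. We have $g_j\,\partial_tf^q=\partial_t\Psi_j$, where $\Psi_j=\int_0^fq\,r^{q-1}(r-k_jz)_+\,dr$. Moreover $\Psi_j\le f^\ps1_{\{g_j>0\}}$, and $\Psi_j\ge c4^{-j}f^\ps$ on $\{g_{j+1}>0\}$. The source terms are at most $Cf^\ps1_{\{g_j>0\}}$. By \eqref{alg},
\begin{equation}\label{DGen}
\sup_{t>t_{j+1}}\int_{\{g_{j+1}>0\}}f^\ps+\int_{t_{j+1}}^0\!\int(|\nabla f|+|\nabla z|)^{p-2}|\nabla g_j|^2\le C8^jY_j .
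\end{equation}
The Sobolev inequality gives $(\int_{\{g_{j+1}>0\}}f^\ps)^{p/\ps}\le C^j\int|\nabla g_j|^p$ for $j\ge1$. Since $1-p/\ps=p/n$, we obtain
\begin{equation}\label{DG1}
Y_{j+1}\le C^jY_j^{p/n}D_j .
\end{equation}

If $p\ge2$, then \eqref{DGen} gives $D_j\le C^jY_j$. So $D_1$ is small with $\delta$, and $D_{j+1}\le C^jY_j^{p/n}D_j$.

If $p<2$, then H\"older's inequality and \eqref{DGen} give
\[
D_j\le C^jY_j^{p/2}\Big(\int_{t_{j+1}}^0\!\int_{\{g_j>0\}}|\nabla f|^p+|\nabla z|^p\Big)^{1-p/2}.
\]
Again $D_1$ is small with $\delta$. Test the inequality for $z$ with $g^p/(z+\epsilon)^{p-1}$, where $0\le g\in W_0^{1,p}\cap L^\infty$, and let $\epsilon\to0$. This gives the Hardy inequality
\[
\int_{\{z>0\}}|\nabla z|^p\frac{g^p}{z^p}\le C\int|\nabla g|^p+C\int z^\sigma g^p\le C\int|\nabla g|^p .
\]
With $g=g_j$ it yields $\int_{\{g_{j+1}>0\}}(|\nabla f|^p+|\nabla z|^p)\le C^j\int|\nabla g_j|^p$. By \eqref{DG1},
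\[
D_{j+1}\le C^jY_{j+1}^{p/2}D_j^{1-p/2}\le C^jY_j^{p^2/(2n)}D_j .
\]

In both cases $Y_{j+1}+D_{j+1}\le C^j(Y_j+D_j)^{1+\vartheta}$, with $\vartheta=\vartheta(n,p)>0$, as long as $Y_j+D_j\le1$. If $\delta$ is small, then $Y_j\to0$. This is the assertion.
\end{proof}

\section{Barriers and Linearization}\label{app:barrier}

\begin{proof}[\normalfont\textbf{Proof of Lemma~\ref{lem:barrier}}]
We use barriers $F=U+\psi(U,s)$. For these,
\[
\cP F=qF^{q-1}\psi_s+(1+\psi_U)^{p-1}U^q-F^q-(p-1)(1+\psi_U)^{p-2}\psi_{UU}|\nabla U|^p .
\]
At points where $|\psi|\le U/2$ and $|\psi_U|\le\frac12$, \eqref{gradU} turns this into
\begin{equation}\label{PF}
U^{1-q}\cP F=c_1\psi_s+c_2U\psi_U-c_3|y|^{p'}U^2\psi_{UU}+O(|\psi|),
\end{equation}
where the functions $c_1,c_2,c_3$ lie between positive constants. By Lemma~\ref{lem:comp}, an upper barrier needs $\cP F\ge0$ only where $F<W$, and a lower barrier needs $\cP F\le0$ only where $F>W$.

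(a) Take $\psi=\pm Ne^{As}$. On the relevant set $|\psi|\le|v|\le U/4$, and \eqref{PF} has the right sign if $A$ is large.

(b) Let $r_1$ be a large constant. In $B_{r_1}$ the claim is trivial for large $C$. In $B_\varrho\setminus B_{r_1}$ take
\[
\psi=b_\pm\pm\big(2N(1-s)+AU^{\theta_0}\big),\qquad A\,U(r_1)^{\theta_0}=2N .
\]
Since $|b_\pm|\le N$, the barriers enclose $W$ on the parabolic boundary. Since $|b_\pm|\le U(\varrho)/4\le U/4$, on the relevant set we have $|\psi|\le U/4$ and $AU^{\theta_0}\le U/2$. So \eqref{PF} applies. As $\alpha\theta_0\le1$, the function $|y|^{p'}U^{\theta_0}$ is nondecreasing in $|y|$. Therefore
\[
\pm U^{1-q}\cP F\ge c|y|^{p'}AU^{\theta_0}-CN\ge(2c\,r_1^{p'}-C)N\ge0 .
\]

(c) Take $\psi=\pm\big(\max|b_\pm|+N(1-s)+AN(U-U(\varrho))\big)$, and note that $0\le U-U(\varrho)\le C\varrho^{p'}$. If $AN\le\frac12$, then \eqref{PF} gives $\pm U^{1-q}\cP F\ge N(cA-C-CA\varrho^{p'})$. This is nonnegative if $A$ is a large constant and $\varrho$ is small.
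\end{proof}

\begin{proof}[\normalfont\textbf{Proof of Lemma~\ref{lem:lin}}]
Let $\chi$ be a cutoff between $B_{2\varrho}$ and $B_{4\varrho}$. Test the difference of the equations of $W$ and $U$ with $\chi^{\max\{p,2\}}v$. The time term is the derivative of a function lying between $0$ and $CU^{q-1}v^2$, and the source term is at most $CU^{q-1}v^2$. By \eqref{alg} and Young's inequality, the left side of \eqref{cacc} is at most
\[
CN^2\int_{B_{4\varrho}}U^{q-1}+CN^2\varrho^{-2}\int_{B_{4\varrho}\setminus B_{2\varrho}}|\nabla U|^{p-2}\le CN^2\varrho^\beta .
\]
For $p>2$ there is also a term $|v|^p|\nabla\chi|^p$. It is covered by the second integral, because $|v|\le U\le C\varrho|\nabla U|$ on the annulus.

For \eqref{linid}, test the same difference with $\zeta$. Use $|W^q-U^q-qU^{q-1}v|\,U\le CU^{q-1}v^2$ and
\[
|\cA(\xi+\xi')-\cA(\xi)-D\cA(\xi)\xi'|\,|\xi|\le C(|\xi|+|\xi'|)^{p-2}|\xi'|^2 ,
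\]
together with \eqref{cacc}. The last inequality is Taylor's formula if $|\xi'|\le|\xi|/2$. Otherwise its left side is at most $C|\xi'|^p$.
\end{proof}

\section{The Liouville Theorem}\label{app:Liouville}

\begin{proof}[\normalfont\textbf{Proof of Lemma~\ref{lem:Liouville}}]
\step{1} Let $h=0$. Away from the origin, $\phi$ is smooth. By \eqref{JU}, the functions $\cosh(2\kappa_0s)U^{3/4}$ and $\cosh(s)U^{\theta_0/2}$ are supersolutions in $\{|y|\ge r_1\}$ for large $r_1$. Any positive multiple of the second one dominates $|\phi|$ as $|y|\to\infty$ and as $s\to-\infty$. The maximum principle gives
\[
|\phi|\le C\cosh(2\kappa_0s)U^{3/4}+\eta\cosh(s)U^{\theta_0/2}
\]
for every $\eta>0$, and we let $\eta\to0$. In particular the norm of $\phi(s)$ in $L^2(U^{q-1}dy)$ is at most $Ce^{2\kappa_0|s|}$.

Next we check that $\phi\in L^2_{\rm loc}(\R;\cH)$. By Caccioppoli's inequality, the weighted energy of $\phi$ on $\{R<|y|<2R\}$ over a bounded time interval is $O(R^{-\beta/2})$. The same bound holds for the error made by cutting off $\phi$ at radius $R$. Near the origin, replace $\phi$ in $B_r$ by its mean over $B_{2r}\setminus B_r$, and interpolate on this annulus. By the Poincar\'e inequality on the annulus, the error is at most $C\int_{B_{2r}}|\nabla U|^{p-2}|\nabla\phi|^2$, which tends to zero with $r$.

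We may now test the equation with the eigenfunctions of $(qU^{q-1})^{-1}\cJ$. The coefficient belonging to an eigenvalue $\varsigma$ is a multiple of $e^{\varsigma s}$. By the growth bound it vanishes unless $\varsigma=0$. So $\phi$ is a stationary element of $\cK$.

\step{2} For general $h$, apply Step~1 to $\phi(\cdot,\cdot+s_0)-\phi$. This difference is a stationary element of $\cK$, and it is additive and continuous in $s_0$. Hence $\phi(s)=\phi(0)+sZ$ with $Z\in\cK$.

Let $Y\in\{U,Z_0,\dots,Z_n\}$, and let $\chi$ be a cutoff between $B_R$ and $B_{2R}$. The argument of Step~1 at the origin shows that $\chi\phi(s)\in\cH$ for a.e.\ $s$. So we may test with $\chi Y\in\cH$ and use that $Y$ is an eigenfunction. Splitting $\phi=(\phi+h)-h$, we get
\[
q\int U^{q-1}Z\chi Y=\int(\phi+h)\,\cJ(\chi Y)-hq\int U^{q-1}\chi Y .
\]
The function $\cJ(\chi Y)-\chi\cJ Y$ is supported in $B_{2R}\setminus B_R$ and is bounded in $L^1$, uniformly in $R$. Since $\phi+h\to0$ at infinity, letting $R\to\infty$ gives
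\begin{equation}\label{flux}
q\int U^{q-1}ZY=\int(\phi+h)\,\cJ Y-hq\int U^{q-1}Y .
\end{equation}
For $Y=U$ the left side vanishes. Since $\cJ U=\sigma U^q$, we get $\sigma\int U^q\phi=(p-1)h\int U^q$, which is the second formula of the lemma. For $Y=Z_i$ with $i\ge1$ the right side of \eqref{flux} vanishes, so $Z$ is a multiple of $Z_0$.

It remains to take $Y=Z_0$. Integration by parts gives $\int U^{q-1}Z_0=-\frac\alpha q\int U^q$. Also $Z_0=\alpha U(1-p'\xi)$, where $\xi=\gamma|y|^{p'}/(1+\gamma|y|^{p'})$. Under the normalized measure $U^\ps dy$, the variable $\xi$ has the beta distribution with parameters $n/p'$ and $n/p$. Its mean is $1/p'$ and its variance is $1/(pp'(n+1))$. Therefore
\[
\int U^{q-1}Z_0^2=\frac{\alpha^2}{(p-1)(n+1)}\int U^\ps ,
\]
and \eqref{flux} gives $Z=\alpha^{-1}c_*hZ_0$.
\end{proof}

\end{document}
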